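# Hydrodynamic limit of the disordered lattice gas in unbounded ergodic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the quenched hydrodynamic limit of the exclusion process with site disorder for every stationary ergodic field with a suitable exponential moment, in every dimension. For i.i.d. fields in dimension $d\ge2$ we need no moment at all. For i.i.d. fields in $d=1$ with bounded rates we find the exact condition for non-trivial diffusion. This solves a problem posed by Quastel and removes his mixing hypothesis. The proof uses no spectral gap estimate for the exclusion dynamics.

## 1. Introduction

### The model

Let $\alpha=(\alpha_x)_{x\in\mathbb Z^d}$ be a real random field whose law $\mathbb P$ is stationary and ergodic under the shifts $\tau_z$. Write $B_n=[-n,n]^d\cap\mathbb Z^d$. The letter $e$ runs over the canonical basis, and $\mathrm{Av}$ denotes an average. Identify the torus $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$ with the cube $(-N/2,N/2]^d\cap\mathbb Z^d$, and let $\alpha^N$ be the periodic field that equals $\alpha$ on this cube.

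In a configuration $\eta\in\{0,1\}^{\mathbb T_N}$, a particle at $x$ jumps to an empty neighbour $y$ at rate $N^2r_{xy}$, where $r_{xy}=r_{y-x}(\alpha_x,\alpha_y)$ is Borel. The empirical measure is $\pi^N_t=\mathrm{Av}_x\,\eta_x(t)\delta_{x/N}$. Put
$$p_x^\lambda=\frac{e^{\alpha_x+\lambda}}{1+e^{\alpha_x+\lambda}},\qquad q^\lambda_x=1-p^\lambda_x,\qquad \mu^\lambda=\bigotimes_x \mathrm{Ber}(p_x^\lambda),\qquad w^\lambda_{xy}=r_{xy}\,p_x^\lambda q_y^\lambda .$$
We omit the superscript when $\lambda=0$. Throughout we assume
$$w_{xy}=w_{yx},\qquad c\,e^{-|\alpha_x|-|\alpha_y|}\le w_{xy}\le C. \tag{1.1}$$
The first condition is detailed balance. Note that $e^{-|\lambda|}\le w^\lambda/w\le e^{|\lambda|}$.

Assumption (1.1) holds for the Metropolis (Miller–Abrahams) rates $1\wedge e^{\alpha_y-\alpha_x}$, the heat-bath rates, the trap rates $e^{-\alpha_x}$, and the rates $1+e^{\alpha_y-\alpha_x}$ of [Q]. For bounded fields it covers all the rates of [FM].

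Let $m(\lambda)=\mathbb Ep_0^\lambda$ and $\chi=m'>0$. Set
$$\partial_{xy}F=F|_{\eta_x=0,\eta_y=1}-F|_{\eta_x=1,\eta_y=0},\qquad \Delta_xF=F|_{\eta_x=1}-F|_{\eta_x=0}.$$
For a bounded local function $g(\alpha,\eta)$, let $\underline g$ be the formal sum $\sum_z g\circ\tau_z$. Define symmetric matrices $\sigma$ and $D$ by
$$\xi\cdot\sigma(\lambda)\xi=\inf_g\sum_e\mathbb E\mu^\lambda\big[w^\lambda_{0e}(\xi_e+\partial_{0e}\underline g)^2\big],\qquad D(m(\lambda))=\frac{\sigma(\lambda)}{\chi(\lambda)} . \tag{1.2}$$
This is the diffusion matrix of [FM]. It is Borel and locally bounded on $(0,1)$. We set $D(0)=D(1)=0$; these two values play no role.

Let $\mathcal M$ be the set of measurable $\rho:\mathbb T^d\to[0,1]$, with the weak topology. A *weak solution* is a continuous path in $\mathcal M$ that lies in $L^2(0,T;H^1)$ for all $T$ and satisfies, in distributions,
$$\partial_t\rho=\nabla\cdot(D(\rho)\nabla\rho). \tag{1.3}$$

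### Previous results

Faggionato and Martinelli [FM] derived (1.3) for bounded i.i.d. fields in $d\ge3$. They assumed uniqueness for (1.3), and either continuity of $D$ up to the endpoints or a condition on the initial laws.

The best result I know is due to Quastel [Q]. He removed these extra assumptions and treated all dimensions. His field is **bounded** and satisfies a **quantitative mixing condition**: spatial averages of local functions must converge at the central-limit rate in $L^\gamma$, for some $\gamma\ge\max\{4,2(d+2)/d^2\}$. He writes [Q, §2]: "A nice problem is to consider the case of unbounded field $\alpha$ (the condition that $|\alpha_x|\le B$ is very important for the method)."

The later work [MO] treats open boundaries for i.i.d. fields in $d\ge3$. The results on random environments in [F] and [FGW] concern bond disorder. There the reversible measures are homogeneous, so those results do not apply to this model.

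### New results

**Theorem 1.** Assume (1.1) and one of the following.

- **(A)** $d\ge1$, the field is stationary and ergodic, and $\mathbb Ee^{12|\alpha_0|}<\infty$.
- **(B)** $d\ge2$ and the field is i.i.d., with an arbitrary law on $\mathbb R$.
- **(C)** $d=1$, the field is i.i.d., and $\mathbb Ee^{|\alpha_0|}<\infty$.

(i) $D$ is continuous and positive definite on $(0,1)$. If $\rho_0$ is bounded away from $0$ and $1$, there is a unique weak solution $S_t\rho_0$ bounded away from $0$ and $1$. The maps $S_t$ are $L^1$-contractions, so they extend by continuity to $\mathcal M$. If the field is bounded, $S_t\rho_0$ is the unique weak solution for every $\rho_0\in\mathcal M$.

(ii) For $\mathbb P$-almost every $\alpha$ the following holds. If $\rho_0\in\mathcal M$ and $\pi_0^N\to\rho_0\,d\theta$ in probability, then for all $T>0$ and $H\in C(\mathbb T^d)$,
$$\sup_{t\le T}\Big|\pi^N_t(H)-\int H\,S_t\rho_0\,d\theta\Big|\longrightarrow0\quad\text{in probability.} \tag{1.4}$$

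**Theorem 2.** Assume (1.1), $d=1$, bounded rates $r$, and $\mathbb Ee^{|\alpha_0|}=\infty$. Then $D\equiv0$, and (ii) holds with $S_t\rho_0=\rho_0$.

So for Metropolis or heat-bath rates, **the hydrodynamic limit holds for every i.i.d. field in every dimension**, and condition (C) is sharp. Case (A) covers all ergodic Gaussian fields. It is new even for bounded fields, because no mixing is assumed.

For bounded rates, the identity $w_{xy}^\lambda=(r_{xy}r_{yx}p^\lambda_xq^\lambda_xp^\lambda_yq^\lambda_y)^{1/2}$ shows that $D$ is bounded. Passing to $L^1$ limits, every $S_t\rho_0$ then solves $\partial_t\rho=\sum_{ij}\partial_i\partial_j\int_0^\rho D_{ij}$ in distributions.

The exponent 12 is not claimed to be optimal. The proof uses that the rates do not depend on the occupation of third sites.

### Method

The proof has three main ingredients.

1. A maximum principle keeps $\Delta_x\log f_t$ bounded, where $f_t$ is the density of the process.
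2. With $\eta$ frozen, $x\mapsto\Delta_x\log f_t(\eta)$ is a scalar function on the empty sites. Its increments telescope exactly, which replaces the mesoscopic estimates of [FM, Q].
3. A Lipschitz truncation on configuration space yields the part of Varadhan's theorem on closed forms that we need. The usual proofs [V, KL, BS] require a uniform spectral gap.

We borrow the following ideas: closed forms and their localization by conditional expectations [V, KL, GGM], two-scale limits [ZP], Bernoulli decompositions [AGKW], forward–backward martingales [LZ], and the uniqueness mechanism of [CP]. Apart from textbook facts, the only result quoted is the percolation estimate (3.3).

## 2. Two elementary lemmas

Let $\mathcal L$ be the generator with rates $r_{xy}$ on a finite box or torus. Orienting bonds as $b=(x,x+e)$, we have
$$-\mu^\lambda[F\,\mathcal LG]=\sum_bw^\lambda_b\,\mu^\lambda[\partial_bF\,\partial_bG]. \tag{2.1}$$
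Call $f>0$ *$K$-regular* if $|\Delta_x\log f|\le K$ for all $x$.

**Lemma 3.** If $f$ is $K$-regular, so is $e^{t\mathcal L}f$. If $(x,\eta)$ maximizes $\Delta_xF(\eta)$, then $\Delta_x\mathcal LF(\eta)\le0$.

*Proof.* Use the basic coupling, in which two copies share the Poisson clock of each directed bond. It preserves order and never increases the number of discrepancies. Copies started from $\eta$ (with $\eta_x=0$) and from $\eta+\delta_x$ therefore have the form $\eta(t)$ and $\eta(t)+\delta_{X_t}$. The first claim follows by taking expectations in
$$e^{-K}f(\eta(t))\le f(\eta(t)+\delta_{X_t})\le e^Kf(\eta(t)).$$
For the second, $\Delta_xe^{t\mathcal L}F(\eta)=E[\Delta_{X_t}F(\eta(t))]\le\Delta_xF(\eta)$. Differentiate at $t=0$. ∎

Fix $\alpha$. A *$K$-pair* $(\nu,h)$ on a set $B$ of sites consists of:

- a law $\nu$ on configurations (possibly on a larger set), under which the conditional odds of $\eta_x=1$ given the other variables lie in $[e^{\alpha_x-K},e^{\alpha_x+K}]$ for $x\in B$;
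- functions $(h_{xy})_{x,y\in B}$, with $h_{xx}=0$, which on each finite subset of $B$ have the form $h_{xy}=\partial_{xy}\Psi/f$ with $f$ $K$-regular.

We write $I_b=w_b\,\nu[h_b^2]$. Constants may depend on $K$. For empty sites $x,y$ we have $h_{xy}=(\Psi(\eta+\delta_y)-\Psi(\eta+\delta_x))/f(\eta)$. Hence
$$h_{xy}+h_{yz}=h_{xz}\quad\text{when $x,y,z$ are empty.} \tag{2.2}$$

**Lemma 4.** Let $\gamma\subset B$ be a self-avoiding path from $u$ to $v$. Let $A_\gamma$ be the event that $u,v$ are empty and the interior $\gamma^\circ$ is full. Then
$$\|1_{A_\gamma}h_{uv}\|_{L^2(\nu)}\le C\sum_{b\in\gamma}(M_{\gamma,b}I_b)^{1/2},\qquad M_{\gamma,b}=\prod_{x\in\{u,v\}\cup b}e^{|\alpha_x|}.$$

*Proof.* On $A_\gamma$, the configuration $\bar\eta=\eta+\delta_u+\delta_v$ fills $\gamma$. Moving one vacancy along $\gamma$ gives
$$\Psi(\eta+\delta_v)-\Psi(\eta+\delta_u)=\Psi(\bar\eta-\delta_u)-\Psi(\bar\eta-\delta_v)=\sum_{b\in\gamma}\pm\,\partial_b\Psi(\bar\eta).$$
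So $|h_{uv}(\eta)|\le e^{2K}\sum_b|h_b(\bar\eta)|$. If $u\in b$, filling $u$ changes $h_b$ by a factor at most $e^K$. If $u\notin b$, the change of variables that fills $u$ costs a factor at most $e^{K+|\alpha_u|}$ in $\nu$. The same holds for $v$. Finally, $1\le Cw_b\prod_{x\in b}e^{|\alpha_x|}$ by (1.1). ∎

## 3. Selecting an empty site

For $n_0\le L\le\infty$, with $n_0=n_0(d)$, we construct a partially defined map $Y^L(\alpha,\eta)$. It depends only on the data in $B_L$, and its value is an empty site of $B_L$. Put $L_N=\lfloor\sqrt N\rfloor$ and
$$Y_z^L=z+Y^L\circ\tau_z,\qquad \Gamma^L_e(h)=h_{Y_0^LY_e^L},$$
with $\Gamma_e^L=0$ if either site is undefined.

**Proposition 5.** Under (A), (B) or (C), the maps $Y^L$ can be chosen so that for every $K\in\mathbb N$ there are summable weights $\vartheta_b\ge0$ and functions $\Xi^L(\alpha)$ with the following properties.

(a) For $L\le L'$ and every $K$-pair on $B_{L'+1}$,
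$$\nu(Y^L,Y^{L'}\text{ are not both defined and equal})\le\Xi^{L'}L^{-4}, \tag{3.1}$$
$$\|\Gamma_e^L(h)\|_{L^{3/2}(\nu)}^2\le\Xi^{L'}\sum_{b\subset B_{L'+1}}\vartheta_bI_b . \tag{3.2}$$

(b) $\mathbb E\,\Xi^\infty<\infty$. For almost every $\alpha$, the variables $\Xi^{L_N}(\tau_z\alpha^N)$, with $z$ uniform in $\mathbb T_N$, are uniformly integrable in $N$.

(c) There are a site $x_0$ and an event of positive $\mathbb P$-probability on which $\eta_{x_0}=0$ implies $Y^\infty=x_0$.

*Proof in cases (A) and (C).* Let $Y^L$ be the first empty site among $0,e_1,\dots,Le_1$. Then (c) holds with $x_0=0$.

Let $\mathcal P$ consist of the paths $(0,e_1,\dots,je_1)$ and, for $e\ne e_1$, the paths $(ie_1,\dots,0,e,\dots,e+je_1)$. At most $dn$ of them have $|\gamma|=n$ bonds. If $Y_0^L$ and $Y_e^L$ are defined and distinct, they are the ends of some $\gamma\in\mathcal P$ for which $A_\gamma$ occurs.

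Put $Q_\gamma=\prod_{x\in\gamma^\circ}(p_x^K)^{1/3}$, so that $\nu(\gamma^\circ\text{ is full})\le Q_\gamma^3$. Lemma 4 and Hölder's inequality $\|1_AX\|_{3/2}\le\nu(A)^{1/6}\|1_AX\|_2$ give
$$\|\Gamma_e^L(h)\|_{3/2}\le C\sum_{\gamma\in\mathcal P,\ \gamma\subset B_{L+1}}\ \sum_{b\in\gamma}(Q_\gamma M_{\gamma,b}I_b)^{1/2}.$$
By Cauchy–Schwarz, (3.2) holds with
$$\vartheta_b=\sum_{\gamma\in\mathcal P,\ \gamma\ni b}|\gamma|^{-4},\qquad \Xi^L=C\sum_{\gamma\in\mathcal P,\ \gamma\subset B_{L+1}}\ \sum_{b\in\gamma}|\gamma|^4Q_\gamma M_{\gamma,b}.$$
The event in (3.1) forces the interior of $(0,\dots,(L+1)e_1)$ to be full, so (3.1) holds too. It remains to prove (b).

In case (A), use $p_x^K\le\exp(-ce^{-|\alpha_x|})$. For $|\gamma|\ge2$, Jensen's inequality gives
$$Q_\gamma\le C\Big(\sum_{x\in\gamma^\circ}e^{-|\alpha_x|}\Big)^{-8}\le C|\gamma|^{-8}\mathrm{Av}_{x\in\gamma}e^{8|\alpha_x|}.$$
The product $M_{\gamma,b}$ has at most four factors. By Young's inequality, for every $\gamma$ with ends $u,v$,
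$$Q_\gamma M_{\gamma,b}\le C|\gamma|^{-8}\Big(\mathrm{Av}_{x\in\gamma}e^{12|\alpha_x|}+\sum_{x\in\{u,v\}\cup b}e^{12|\alpha_x|}\Big).$$
Hence $\Xi^\infty\le\sum_x\vartheta'_xe^{12|\alpha_x|}$ with summable deterministic weights $\vartheta'_x$. The variables $e^{12|\alpha_z^N|}$ are uniformly integrable by the ergodic theorem, and (b) follows.

In case (C), independence gives $\mathbb E[Q_\gamma M_{\gamma,b}]\le Cs^{|\gamma|}$ with $s<1$, so $\mathbb E\,\Xi^\infty<\infty$. Consider the terms of $\Xi^{L_N}(\tau_z\alpha^N)$ for which $z+\gamma$ stays in $(-N/2,N/2]$. They are terms of $\Xi^\infty(\tau_z\alpha)$, which is uniformly integrable by the ergodic theorem. In all other terms, $z+\gamma$ crosses one fixed bond of the torus. Their total over all $z$ is stochastically dominated by one integrable variable: the corresponding sum over all intervals of $\mathbb Z$ containing a given bond. By Borel–Cantelli this total is almost surely $o(N)$, which proves (b).

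*Proof in case (B).* We use the following estimate of Deuschel and Pisztora [DP]. For i.i.d. site percolation in $d\ge2$ with density close enough to 1,
$$P\big(B_n\text{ contains no open cluster with at least }\tfrac34|B_n|\text{ sites}\big)\le Ce^{-cn^{d-1}}. \tag{3.3}$$
Call $x$ open if $|\alpha_x|\le a_*$, with $a_*$ so large that (3.3) applies. Let $\mathcal C_n$ be the cluster in (3.3), when it exists. By counting, for $n\ge n_0(d)$ it meets $\mathcal C_{n+1}$ and $e+\mathcal C_n\circ\tau_e$ whenever these exist. Define:

- $R^L$, the least $n\ge n_0$ such that $\mathcal C_j$ exists for all $n\le j\le L$;
- $\varrho^L$, the least $n\in[R^L,L]$ such that $\mathcal C_n$ has an empty site ($\infty$ if there is none);
- $Y^L$, the lexicographically first empty site of $\mathcal C_{\varrho^L}$.

Then $R^L$ is nondecreasing in $L$, and $R^\infty$ has all moments. For (c), take a site $x_0$ that is the first site of $\mathcal C_{R^\infty}$ with positive probability.

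If $\varrho^{L'}\le L<\infty$, then $Y^L=Y^{L'}$. Moreover,
$$\nu(\varrho^{L'}>L)\le1_{\{R^{L'}>L\}}+Ce^{-cL}.$$

Now put $R=R^L\vee R^L\circ\tau_e$ and $\varrho=\varrho^L\vee\varrho^L\circ\tau_e$. For $n>R$ we have $\nu(\varrho=n)\le Ce^{-cn}$. On $\{\varrho=n\}$, both selected sites lie in
$$\bigcup_{R^L\le j\le n}\mathcal C_j\ \cup\bigcup_{R^L\circ\tau_e\le j\le n}(e+\mathcal C_j\circ\tau_e).$$
This is a connected set of open sites in $B_{n+1}$, determined by $\alpha$. Join each pair of its points by a self-avoiding path inside it. Split the path at its empty sites using (2.2), and apply Lemma 4 to each possible subpath. With Hölder's inequality we get, for some $k=k(d)$,
$$\|\Gamma^L_e(h)\|_{3/2}\le C\sum_{R\le n\le L}n^k\,\nu(\varrho=n)^{1/6}\Big(\sum_{b\subset B_{n+1}}I_b\Big)^{1/2}.$$
So (a) holds with $\vartheta_b=(1+\mathrm{dist}(0,b))^{-d-1}$ and $\Xi^L=C(R^L+\sum_eR^L\circ\tau_e)^{k'}$, for a large $k'$.

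For (b), note that $\Xi^{L_N}(\tau_z\alpha^N)\le\Xi^\infty(\tau_z\alpha)$ unless $z$ is within distance $L_N+1$ of the boundary of the cube. These exceptional $z$ contribute to the average over $z$ a variable of $L^4(\mathbb P)$-norm $O(N^{-1/2})$. It tends to zero almost surely by Borel–Cantelli. ∎

## 4. Closed forms and Fick's law

In this section $\lambda$ is fixed. We write $\mu,p,q,w$ for $\mu^\lambda,p^\lambda,q^\lambda,w^\lambda$, and we put $E=\mathbb E\mu^\lambda$ and $Y=Y^\infty$. The joint law of $(\alpha,\eta)$ is ergodic, being a factor of the product of $\mathbb P$ and an i.i.d. field.

A *closed form* is a family of functions $h_{xy}(\alpha,\eta)$, with $h_{xx}=0$, such that:

- $h_{x+z,y+z}=h_{xy}\circ\tau_z$;
- on each finite set of sites, $h_{xy}=\partial_{xy}\Psi$ almost surely, for some measurable *potential* $\Psi$;
- $\|h\|^2=\langle h,h\rangle<\infty$, where $\langle h,k\rangle=\sum_eE[w_{0e}h_{0e}k_{0e}]$.

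We identify $\xi\in\mathbb R^d$ with the closed form $\xi\cdot(y-x)$. Define the *slope* $a(h)\in\mathbb R^d$ by $a_e(h)=E\,h_{Y_0Y_e}$. Put $\|X\|_*=\mathbb E\|X\|_{L^{3/2}(\mu)}$. Proposition 5 gives, locally uniformly in $\lambda$,
$$|a_e(h)|\le\|h_{Y_0Y_e}\|_*\le C\|h\|. \tag{4.1}$$
By (3.1), $Y_0$ is integrable. For empty $x,y$ we have $\partial_{xy}\underline g=\Delta_y\underline g-\Delta_x\underline g$. By stationarity, therefore,
$$a(\xi+\partial\underline g)=\xi . \tag{4.2}$$

**Theorem 6.** Every closed form $h$ of slope $a$ satisfies $\|h\|^2\ge a\cdot\sigma(\lambda)a$.

*Proof.* Let $k=h-a$, which has slope zero. We take $\Lambda=B_\ell$ and $V=|\Lambda|$. The symbol $o(\cdot)$ refers to $\ell\to\infty$.

**Step 1: sublinearity.** By (2.2), $\phi(z)=k_{Y_0Y_z}$ satisfies $\phi(z+z')=\phi(z)+\phi(z')\circ\tau_z$. The mean ergodic theorem holds in the shift-invariant norm $\|\cdot\|_*$, since bounded functions are dense. So $\phi(ne)/n$ converges in this norm. Its limit is invariant under every shift, because
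$$\phi(ne)\circ\tau_{e'}-\phi(ne)=\phi(e')\circ\tau_{ne}-\phi(e').$$
The limit thus equals $E\phi(e)=0$. Adding up coordinates gives $\|\phi(z)\|_*=o(|z|)$.

Let $\mathcal G$ be the set of $x$ such that $p_x,q_x\ge\varepsilon$ and $\tau_{x-x_0}\alpha$ lies in the event of Proposition 5(c). Fix $\varepsilon>0$ so small that $\mathcal G$ has positive density. If $x,y\in\mathcal G$ are empty, then $k_{xy}=\phi(y-x)\circ\tau_{x-x_0}$. Since $k_{xy}$ does not depend on $\eta_x,\eta_y$,
$$\|1_{\{x,y\in\mathcal G\}}k_{xy}\|_*=o(|x-y|)\qquad\text{as }|x-y|\to\infty. \tag{4.3}$$

**Step 2: a potential with small derivatives $\Delta_x$.** For $\zeta\in\{0,1\}^\Lambda$ with $|\zeta|$ particles, put
$$s=|\zeta|-\Big\lfloor\sum_{x\in\Lambda} p_x\Big\rfloor,\qquad W=e^{s^2/8V}.$$
Flipping one site changes $W$ by a bounded factor. By Hoeffding's inequality, $\mu[W^8]\le C$ uniformly in $\alpha$ and $\ell$.

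We build a reservoir $\mathcal R$ by including each site of $\mathcal G\cap B_{A\ell}\setminus\Lambda$ independently with probability $\varepsilon$. Given $\mathcal R$, take the $\eta_y$ independent, with mean $1/2$ on $\mathcal R$, mean $(p_y-\varepsilon/2)/(1-\varepsilon)$ on the rest of $\mathcal G\cap B_{A\ell}\setminus\Lambda$, and mean $p_y$ elsewhere. The law of $\eta$ given $\alpha$ is still $\mu$.

Let $M=|\mathcal R|$. Fix the integer $A$ so large that the event $\Omega=\{M\ge64V\}$ has probability tending to 1. Let $\mathcal O$ be the $\sigma$-field generated by $\alpha$, $\mathcal R$, and $\eta$ outside $\Lambda\cup\mathcal R$.

Condition on $\mathcal O$ and work on $\Omega$. For a function $X$ of $\eta$, define $\widetilde X(\zeta)$ as its mean under the following procedure:

- set $\eta_\Lambda=\zeta$;
- choose an integer $i$ uniformly with $|i-M/2|\le\sqrt M$;
- place $j=i-s(\zeta)$ particles uniformly on $\mathcal R$.

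Here $M/4\le j\le3M/4$. The standard bound $2^{-M}\binom Mj\ge cM^{-1/2}e^{-4(j-M/2)^2/M}$, together with $(j-M/2)^2\le2M+2s^2$, gives
$$|\widetilde X|\le CW\,E\big[|X|\ \big|\ \mathcal O,\eta_\Lambda\big]. \tag{4.4}$$

Let $\Psi$ be a potential of $k$ on $B_{A\ell}$, and put $\bar h_b=\mu[h_b\mid\eta_\Lambda]$. Exchanges preserve $s$. So for $b\subset\Lambda$, the function $a_b+\partial_b\widetilde\Psi$ equals $\widetilde{h_b}$ evaluated with exactly one particle on $b$. By (4.4), martingale convergence and stationarity,
$$\sum_{b\subset\Lambda}E\big[1_\Omega w_bW^{-2}(a_b+\partial_b\widetilde\Psi-\bar h_b)^2\big]\le C\sum_{b\subset\Lambda}E[w_b(h_b-\bar h_b)^2]=o(V). \tag{4.5}$$

Adding a particle at $x\in\Lambda$ lowers $j$ by one. Removing a uniform point from a uniform $j$-subset leaves a uniform $(j-1)$-subset. Hence, for $\zeta_x=0$,
$$\Delta_x\widetilde\Psi(\zeta)=\widetilde X(\zeta),\qquad X=|\eta_{\mathcal R}|^{-1}\sum_{y\in\mathcal R}\eta_yk_{yx}.$$
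Using $j\ge V$, (4.4), Hölder's inequality with $\mu[W^3]\le C$, and (4.3), we obtain
$$\sum_{x\in\Lambda}E\big[1_\Omega1_{\{x\in\mathcal G\}}|\Delta_x\widetilde\Psi|\big]\le\frac CV\sum_{x,y\in B_{A\ell}}\|1_{\{x,y\in\mathcal G\}}k_{xy}\|_*=o(\ell V). \tag{4.6}$$

**Step 3: Lipschitz truncation.** Fix $\kappa\ge1$. For $U:\{0,1\}^\Lambda\to\mathbb R$, put $F=U+\sum_{x\in\Lambda}(a\cdot x)\eta_x$ and $\mathcal D(F)=\sum_{b\subset\Lambda}w_b\,\mu[(\partial_bF)^2]$. For each $\alpha$, let $U$ be the mean-zero minimizer of
$$\mathcal J(U)=\mathcal D(F)+\kappa\ell^{-2}\sum_{x\in\Lambda\cap\mathcal G}\mu[(\Delta_xU)^2].$$
It is unique if $\Lambda\cap\mathcal G\neq\emptyset$. Otherwise we choose it so that $F$ is constant. We have $\mathcal J(U)\le\mathcal J(0)\le CV$, and for every function $\varphi$ of $\eta_\Lambda$,
$$\sum_{b\subset\Lambda}w_b\,\mu[\partial_bF\,\partial_b\varphi]=-\kappa\ell^{-2}\sum_{x\in\Lambda\cap\mathcal G}\mu[\Delta_xU\,\Delta_x\varphi]. \tag{4.7}$$

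We claim that, with $C$ independent of $\alpha$ and $\kappa$,
$$|\Delta_xF|+|\Delta_xU|\le C\ell\qquad\text{for all }x\in\Lambda. \tag{4.8}$$
The pointwise form of (4.7) is
$$\mathcal LF+\sum_yc_y(p_y-\eta_y)\Delta_yU=0,\qquad c_y=\kappa\ell^{-2}1_{\{y\in\mathcal G\}}/(p_yq_y).$$
The unique minimizer depends continuously on the coefficients $c_y$, so it suffices to treat the case where all $c_y>0$. At a maximizer $(x,\eta)$ of $\Delta_xF(\eta)$,
$$c_x\Delta_xU=\Delta_x\mathcal LF+\sum_{y\ne x}c_y(p_y-\eta_y)\Delta_y\Delta_xF\le0,$$
by Lemma 3 and maximality. So the maximum is at most $a\cdot x$. The minimum is treated in the same way, and (4.8) follows.

Now take $\varphi=W^2(F-\mu F)$ in (4.7). The Efron–Stein inequality and (4.8) give $\mathrm{Var}_\mu F\le C\ell^2V$. Also $|\Delta_xW^2|\le CW^2(1+|s|)/V$, which has $L^2(\mu)$-norm $O(V^{-1/2})$. Thus $\mu|\Delta_x\varphi|\le C\ell$. Since exchanges preserve $W$, we get
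$$\sum_{b\subset\Lambda}w_b\,\mu[W^2(\partial_bF)^2]\le C\kappa V. \tag{4.9}$$

Next take $\varphi=U-\widetilde\Psi$, conditionally on $\mathcal O$. On $\Omega$, (4.7) and (4.8) give
$$\mathcal D(F)\le\sum_{b\subset\Lambda}w_b\,\mu[\partial_bF\,(a_b+\partial_b\widetilde\Psi)]+C\kappa\ell^{-1}\sum_{x\in\Lambda\cap\mathcal G}\mu|\Delta_x\widetilde\Psi| .$$
Take expectations. By (4.6), the last term contributes $o(V)$. By (4.5), (4.9) and Cauchy–Schwarz, we may replace $a_b+\partial_b\widetilde\Psi$ by $\bar h_b$ at cost $o(V)$. Off $\Omega$ we use $\mathcal D(F)\le CV$. Therefore $\mathbb E\mathcal D(F)\le(V\,\mathbb E\mathcal D(F))^{1/2}\|h\|+o(V)$, and so
$$\limsup_{\ell\to\infty} V^{-1}\mathbb E\mathcal D(F)\le\|h\|^2 . \tag{4.10}$$

**Step 4: $\Delta_xU$ is small on average.** Call $x$ *$n$-tame* if $x+B_n$ lies in $\Lambda$, meets $\mathcal G$, and has $|\alpha|\le n$ at all its sites. For such $x$, choose $y\in\mathcal G\cap(x+B_n)$. If $y\neq x$, we have
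$$\Delta_xU|_{\eta_y=i}-\Delta_yU|_{\eta_x=i}=\partial_{yx}U\qquad(i=0,1).$$
Writing the exchange of $x$ and $y$ as a product of nearest-neighbour exchanges in $x+B_n$ gives
$$\mu[(\Delta_xU)^2]\le C_n\Big(\mu[(\Delta_yU)^2]+\sum_{b\subset x+B_n}w_b\,\mu[(\partial_bU)^2]\Big).$$
Since $\mathcal J(U)\le CV$, the sum over tame $x$ is at most $C_nV(\ell^2/\kappa+1)$. The expected fraction of other sites tends to zero as $\ell\to\infty$ and then $n\to\infty$. At those sites we use (4.8). Hence
$$\lim_{\kappa\to\infty}\limsup_{\ell\to\infty}\ \frac1{\ell^2V}\sum_{x\in\Lambda}E[(\Delta_xU)^2]=0. \tag{4.11}$$

**Step 5: a competitor in (1.2).** Fix $\delta\in(0,1)$. Let $U_j=\mu[U\mid\eta_{B_j}]$, and let $g$ be the average of $U_j$ over the integers $j\in[(1-\delta)\ell,\ell]$. For a bond $b$ there are three cases.

- If $b\subset B_j$, then $a_b+\partial_bU_j=\mu[\partial_bF\mid\eta_{B_j}]$.
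- If $b\cap B_j=\emptyset$, then $\partial_bU_j=0$.
- If $b\cap B_j=\{x\}$, then $\partial_bU_j=\pm\mu[\Delta_xU\mid\eta_{B_j}]$. This happens for at most one $j$.

The function $g$ is bounded and local in $\eta$. By approximation in $\alpha$, we may use $g/|B_{\ell+1}|$ in (1.2). Jensen's inequality and stationarity give
$$a\cdot\sigma a\le\mathrm{Av}_{x\in B_{\ell+1}}\sum_eE[w_{x,x+e}(a_e+\partial_{x,x+e}g)^2].$$
By the three cases and Minkowski's inequality,
$$(a\cdot\sigma a)^{1/2}\le\Big(\frac{\mathbb E\mathcal D(F)}V+C\delta+o(1)\Big)^{1/2}+\frac C\delta\Big(\frac1{\ell^2V}\sum_{x\in\Lambda}E[(\Delta_xU)^2]\Big)^{1/2}.$$
Let $\ell\to\infty$, then $\kappa\to\infty$, then $\delta\to0$, and use (4.10) and (4.11). ∎

**Corollary 7 (Fick's law).** Let $h$ be a closed form with $\langle h,\partial\underline g\rangle=0$ for all bounded local $g$. Then $\langle h,\xi\rangle=\xi\cdot\sigma(\lambda)a(h)$ for all $\xi\in\mathbb R^d$.

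*Proof.* Apply Theorem 6 to $\xi+\partial\underline g+th$, use (4.2), and take the infimum over $g$. With $a=a(h)$, this gives
$$2t\langle h,\xi\rangle+t^2\|h\|^2\ge2t\,\xi\cdot\sigma a+t^2a\cdot\sigma a\qquad\text{for all }t\in\mathbb R.$$
Divide by $t$ and let $t\to0$ from both sides. ∎

## 5. Uniqueness

A *cylinder function* $\Phi$ is a polynomial in finitely many Fourier coefficients of $\rho$. Let $\Phi'(\rho)$ denote its $L^2$-gradient. A *statistical solution* is a continuous family $(P_t)_{t\le T}$ of laws on $\mathcal M$ such that $\int_0^T\!\int\|\rho\|^2_{H^1}dP_t\,dt<\infty$ and, for all cylinder functions $\Phi$,
$$\int\Phi\,dP_t-\int\Phi\,dP_0=-\int_0^t\!\!\int\!\!\int_{\mathbb T^d}\nabla\Phi'(\rho)\cdot D(\rho)\nabla\rho\;d\theta\,dP_s\,ds. \tag{5.1}$$
Weak solutions correspond to families of point masses.

**Lemma 8.** Let $P$ and $P'$ be statistical solutions whose profiles take values in a compact interval $I$ on which $D$ is bounded. Then
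$$\iint\|u-v\|_{L^1}\,dP_t(u)\,dP'_t(v)\le\iint\|u-v\|_{L^1}\,dP_0(u)\,dP'_0(v).$$
In particular, if $P_0$ is a point mass, so is every $P_t$.

*Proof.* Let $\iota\ge0$ be a smooth mollifier on $\mathbb T^d$, and let $\beta$ be a mollification of $|\cdot|$. Set
$$\Phi(u,v)=\iint\beta(u(x)-v(y))\,\iota(x-y)\,dx\,dy.$$
By the product rule, the two-variable version of (5.1) holds for $P_t\otimes P_t'$ and cylinder functions. It extends to $C^1$ functions of finitely many Fourier coefficients. It then extends to $\Phi$, by Fourier truncation of $u$ and $v$ and dominated convergence, using the $H^1$ bound.

Write $G(x,y)=\beta'(u(x)-v(y))\iota(x-y)$. The rate of change associated with $\Phi$ is
$$-\iint\big[\nabla_xG\cdot D(u)\nabla u-\nabla_yG\cdot D(v)\nabla v\big]dx\,dy.$$
We may replace both $\nabla_xG$ and $\nabla_yG$ by their sum $\beta''\iota\,(\nabla u-\nabla v)$, because the added terms are total derivatives.

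Put $\Sigma=D^{1/2}$ and $\mathcal E(s,s')=D(s)+D(s')-2\Sigma(s)\Sigma(s')$. Then $|\mathcal E(s,s')|\le C|\Sigma(s)-\Sigma(s')|$, and the rate equals
$$-\iint\beta''\iota\,|\Sigma(u)\nabla u-\Sigma(v)\nabla v|^2+\iint\beta''\iota\,\nabla u\cdot\mathcal E(u,v)\nabla v .$$

For a bounded Borel function $\varphi$ on $I^2$, let $\hat\varphi(s,s')=\int_{\min I}^s\int_{\min I}^{s'}\varphi$. Then
$$\iint\varphi(u,v)\,\partial_iu\,\partial_jv\;\iota=\iint\hat\varphi(u,v)\,\partial_{x_i}\partial_{y_j}\iota .$$
This is the chain rule when $\varphi$ is a product of continuous functions, and it follows in general by a monotone class argument. The rate is therefore at most
$$C\|\iota\|_{C^2}\iint_{I^2}\beta''(s-s')|\Sigma(s)-\Sigma(s')|\,ds\,ds'.$$
This bound does not depend on $u,v$. It tends to zero as $\beta\to|\cdot|$, by continuity of translations in $L^1$. Letting $\iota\to\delta_0$ proves the inequality. For the last claim, take $P'=P$. ∎

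## 6. Regular initial laws

We return to the convention $\mu=\mu^0$, $w=w^0$.

**Proposition 9.** Assume (A), (B) or (C). For almost every $\alpha$ the following holds for all $K\in\mathbb N$ and along any subsequence. Suppose that the initial laws are $f_0\mu$ with $f_0$ $K$-regular, and that $\pi_0^N\to\rho_0\,d\theta$ in probability. Then there is a weak solution starting from $\rho_0$ with values in $[m(-K),m(K)]$, and (1.4) holds with this solution.

*Proof.* By Lemma 8 such a solution is unique, so we may pass to subsequences freely.

**Step 1: energy and regularity in time.** By reversibility, the law at time $t$ is $\nu_t=f_t\mu$ with $f_t=e^{tN^2\mathcal L}f_0$. By Lemma 3, $f_t$ is $K$-regular. Put $h^N_{xy}=N\partial_{xy}f_t/f_t$. Then $(\nu_t,h^N)$ is a $K$-pair.

Under $\mathbf P_N$, let $t$ be uniform on $[0,T]$, let $\eta$ have law $\nu_t$, and let $z$ be an independent uniform site. *Under $\mathbf P_N$ we label sites relative to $z$.*

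The initial entropy $\mu[f_0\log f_0]$ is at most $KN^d$. By (2.1), the entropy decreases at rate
$$N^2\sum_bw_b\,\mu[\partial_bf_t\,\partial_b\log f_t]\ge e^{-2K}\sum_bw_b\,\nu_t[(h_b^N)^2].$$
Hence
$$\mathbf E_N[w_{0e}(h^N_{0e})^2]\le C. \tag{6.1}$$
Also by (2.1), for any $F(t,\eta)$,
$$\int_0^TN^2\nu_t[\mathcal LF]\,dt=-T\sum_e\mathbf E_N\big[w_{0e}\,h^N_{0e}\,N^{d+1}\partial_{0e}F\big]. \tag{6.2}$$

For $b=(x,y)$ let $c_b=r_{xy}\eta_x(1-\eta_y)+r_{yx}\eta_y(1-\eta_x)$. Regularity gives $\nu_t[c_b]\le Cw_b$ and $\nu_t[c_b(h_b^N)^2]\le Cw_b\nu_t[(h^N_b)^2]$. The time-reversed process has rates $N^2c_bf_t(\eta^b)/f_t(\eta)$, where $\eta^b$ is $\eta$ exchanged across $b$.

Let $X=\mathrm{Av}_xH_x\eta_x$, where $\nabla_bH:=N(H_y-H_x)$ is bounded. Subtracting the forward and backward Dynkin formulas gives, for all $s\le t\le T$,
$$|X_t-X_s|\le\epsilon_N+\int_s^tN^{-d}\sum_bc_b\,|h_b^N|\,|\nabla_bH|\,du. \tag{6.3}$$
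Here $\epsilon_N$ bounds the two martingale terms, and $E\epsilon_N^2=O(N^{-d})$ by Doob's inequality.

We have $c_b\le C_j$ when $|\alpha|\le j$ on $b$. For smooth $H$, Cauchy–Schwarz, (6.1) and the ergodic theorem therefore give
$$\limsup_NE\sup_{|t-s|\le\delta}|\pi^N_t(H)-\pi^N_s(H)|\le C_H\big(C_j\delta+\mathbb P(|\alpha_0|>j)\big)^{1/2}. \tag{6.4}$$
So, along a subsequence, the law of $\pi^N_t$ converges for every $t$ to some $P_t$, which is continuous in $t$. By (6.4) and Lemma 8, it remains to show that $(P_t)$ is a statistical solution with values in $[m(-K),m(K)]$.

**Step 2: the two-scale limit.** Let $\mathcal A$ be the countable shift-invariant unital $\mathbb Q$-algebra generated by the following bounded local functions of $\alpha$:
$$p_0,\qquad\sqrt{w_{0e}},\qquad1_{\{|\alpha_0|\le j\}},\qquad e^{\pm\alpha_0}1_{\{|\alpha_0|\le j\}},\qquad1_{\{Y^L(\cdot,\eta)=x\}}\ \ (L<\infty).$$
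It separates points and is dense in $L^2(\mathbb P)$. Use it to embed $\mathbb R^{\mathbb Z^d}$ as a Borel subset of a compact metric space on which all its elements are continuous. By the ergodic theorem, for almost every $\alpha$ the law of $(z/N,\tau_z\alpha^N)$ converges there to $d\theta\otimes\mathbb P$. Fix such an $\alpha$ for which Proposition 5(b) also holds for all $K$.

Put $\omega^+_x=q_x\eta_x$ and $\omega_x^-=p_x(1-\eta_x)$. Let $\pi,\pi^\pm$ be the unshifted empirical measures of $\eta,\omega^\pm$, and let $Z=(t,z/N,\pi,\pi^+,\pi^-)$. Along a subsequence, the law of $(Z,\tau_z\alpha^N,\tau_z\eta)$ converges to a law $\mathbf P$ of $(Z,\alpha,\eta)$. In the limit, $Z=(t,\theta,\rho,\rho^+,\rho^-)$, where $\rho,\rho^\pm$ are densities bounded by 1.

A *test function* is a finite sum of products of a continuous function of $Z$, an element of $\mathcal A$, and a local function of $\eta$. Flipping a site, or shifting $z$ by a fixed amount, changes a continuous function of $Z$ by $o(1)$, uniformly. By construction, under $\mathbf P$:

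- $(t,\rho)$ has law $T^{-1}dt\,P_t$;
- $(\theta,\alpha)$ has law $d\theta\otimes\mathbb P$ and is independent of $(t,\rho,\rho^\pm)$;
- given $Z$, the law of $(\alpha,\eta)$ is shift invariant;
- $\rho(\theta)=\mathbf E[\eta_0\mid Z]$ and $\rho^\pm(\theta)=\mathbf E[\omega_0^\pm\mid Z]$.

Let $1_{n,j}$ be the indicator that $|\alpha|\le j$ on $B_n$. Call a sequence $X^N$ *locally bounded* if, for some $n$ and every $j$, $1_{n,j}X^N$ is bounded in $L^2(\mathbf P_N)$. By the Riesz theorem, along a subsequence there is then an $X$ with
$$\mathbf E_N[1_{n,j}X^NG]\to\mathbf E[1_{n,j}XG]\qquad\text{for all $j$ and all test functions }G.$$
We write $X^N\rightharpoonup X$. Bounds in $L^p$ pass to the limit. If $X^N$ is uniformly integrable, the factor $1_{n,j}$ can be dropped.

Let $\mathsf s_n\eta$ be obtained by moving the particles in $B_n$ to the lexicographically first sites of $B_n$. Put
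$$\Psi_n^N=N(f_t-f_t\circ\mathsf s_n)/f_t .$$
Decomposing into nearest-neighbour exchanges and using (6.1), we see that $\Psi^N_n$ and every $h^N_{xy}$ are locally bounded.

**Step 3: local equilibrium.** Let $v_x=e^{\Delta_x\log f_t}\in[e^{-K},e^K]$. Let $\hat v_x$ be the value of $v$ at the site $Y_x^{L_N}$, or 1 if that site is undefined. By (3.1),
$$N(\hat v_e-\hat v_0)=\Gamma_e^{L_N}(h^N)$$
outside an event of probability $O(N^{-2})$. For any event $A$, Hölder's inequality, (3.2) and (6.1) give
$$\mathbf E_N\big[|\Gamma_e^L(h^N)|1_A\big]\le C\,\mathbf E_N\big[\Xi^{L_N}\,\mathbf P_N(A\mid t,z)^{2/3}\big]^{1/2}.$$
By Proposition 5(b), the variables $\Gamma^L_e(h^N)$ with $L\le L_N$ are thus uniformly integrable. Together with (3.1), this yields
$$\lim_{L\to\infty}\limsup_N\mathbf E_N\big|N(\hat v_e-\hat v_0)-\Gamma_e^L(h^N)\big|=0,\qquad\mathbf E_N|\hat v_y-\hat v_0|\le C|y|/N. \tag{6.5}$$
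If $0$ and $x$ are empty, then $v_0-v_x=h^N_{x0}/N$. So local boundedness and (3.1) give
$$\mathbf E_N[(1-\eta_0)|v_0-\hat v_0|]\to0. \tag{6.6}$$

For any function $X$ not depending on $\eta_x$, we have the exact identity
$$\nu_t[X\omega_x^+]=\nu_t[X\omega_x^-v_x]. \tag{6.7}$$
Let $G$ be a test function whose local part does not involve $\eta_0$, and let $y\ne0$ lie outside its support. By (6.5)–(6.7), uniformly in $y$,
$$\mathbf E_N[G(\omega_0^+\omega_y^--\omega_0^-\omega_y^+)]=\mathbf E_N[G\,\omega_0^-\omega_y^-(v_0-v_y)]+o(1)=O(|y|/N)+o(1).$$
Average over $y/N$ against a mollifier of width $\delta$. Let $N\to\infty$ and then $\delta\to0$. We obtain
$$\mathbf E\big[G\,(\omega_0^+\rho^-(\theta)-\omega_0^-\rho^+(\theta))\big]=0.$$

Let $\mathsf p$ be the conditional probability of $\eta_0=1$ given $Z$, $\alpha$ and the other occupation variables. We have shown that
$$q_0\,\mathsf p\,\rho^-(\theta)=p_0(1-\mathsf p)\rho^+(\theta).$$
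By (6.7), the odds $\mathsf p/(1-\mathsf p)$ lie in $[e^{\alpha_0-K},e^{\alpha_0+K}]$. Also $\rho^++\rho^-\ge\mathbb E[p_0\wedge q_0]>0$. Hence $\mathsf p=p_0^\lambda$, where $\lambda=\log(\rho^+(\theta)/\rho^-(\theta))\in[-K,K]$.

By shift invariance the same holds at every site. So *given $Z$, the pair $(\alpha,\eta)$ has law $\mathbb P(d\alpha)\mu^\lambda(d\eta)$*. In particular $\rho(\theta)=m(\lambda)\in[m(-K),m(K)]$, and $Z$ is almost surely a function of $(t,\theta,\rho)$.

By (6.6) and (6.7), any weak limit of $\hat v_0$ equals $e^\lambda$ on $\{\eta_0=0\}$. By (6.5) such a limit is shift invariant. Since some site is almost surely empty,
$$\hat v_0\rightharpoonup e^\lambda. \tag{6.8}$$

**Step 4: the limit form.** Suppose that $\varphi^N/f_t$ is locally bounded and $\varphi^N/f_t\rightharpoonup X$. Let $\eta^x$ be $\eta$ flipped at $x$. Change variables first under $\mu$ and then under $\mu^\lambda$. For test functions $G$ that include a suitable cut-off $1_{n,j}$, this gives
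$$\mathbf E_N\Big[G\,\frac{\varphi^N(\eta^x)}{f_t(\eta)}\Big]\to\mathbf E\big[G(\eta^x)e^{\alpha_x(1-2\eta_x)}X\big]=\mathbf E\big[G\,e^{\lambda(1-2\eta_x)}X(\eta^x)\big].$$
Take a subsequence along which $\Psi_n^N\rightharpoonup\Psi_n$ for all $n$. For $x,y\in B_n$ we have $\partial_{xy}(f_t\circ\mathsf s_n)=0$. So the rule above gives
$$h^N_{xy}\rightharpoonup e^{\lambda(1-\eta_x-\eta_y)}h_{xy},\qquad h_{xy}:=\partial_{xy}\Psi_n . \tag{6.9}$$
In particular, $h_{xy}$ does not depend on $n$. It is shift covariant because $z$ is uniform. By (6.1), $\mathbf E\|h\|^2<\infty$, where the norm is that of Section 4 at $\lambda=\lambda(Z)$. Thus $h$ is a closed form for almost every $Z$.

A direct computation gives $w_{0e}\,\mu^\lambda[e^{\lambda(1-\eta_0-\eta_e)}]=w_{0e}^\lambda$. So, for test functions $G$ whose local part does not involve $\eta_0$ or $\eta_e$,
$$\mathbf E_N[w_{0e}h^N_{0e}G]\to\mathbf E[w^\lambda_{0e}h_{0e}G]. \tag{6.10}$$

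**Step 5: the slope is $\nabla\lambda$.** Let $\Phi(t,\rho)$ be a polynomial in $t$ and finitely many Fourier coefficients, and let $H$ be smooth. Summation by parts in $z$ and (6.8) give
$$\mathbf E_N[\Phi\,H(z/N)\,N(\hat v_e-\hat v_0)]\to-\mathbf E[\Phi\,\partial_eH(\theta)\,e^\lambda].$$
On the other hand, (6.9) and uniform integrability give, for finite $L$,
$$\mathbf E_N[\Phi H\,\Gamma^L_e(h^N)]\to\mathbf E[\Phi H\,e^\lambda\Gamma^L_e(h)].$$
As $L\to\infty$, the right side tends to $\mathbf E[\Phi He^\lambda a_e(h)]$, by the argument for (6.5) applied under $\mathbf P$.

Comparing the two limits by (6.5), we find that for almost every $(t,\rho)$ the function $\theta\mapsto e^\lambda$ has weak gradient $e^\lambda a(h)$. Hence $a(h)=\nabla\lambda$ and $\nabla\rho=\chi(\lambda)\nabla\lambda$. By (4.1), $\mathbf E|\nabla\rho(\theta)|^2<\infty$.

**Step 6: the equation.** Let $g$ be the product of an element of $\mathcal A$ and a monomial in $\eta$. Put
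$$F=N^{-1}\Phi(t,\pi)\,\mathrm{Av}_xH(x/N)\,g(\tau_x\alpha^N,\tau_x\eta).$$
By Dynkin's formula, the left side of (6.2) is $O(1/N)$. Since $\partial_b\Phi=O(N^{-d-1})$,
$$N^{d+1}\partial_{0e}F=\Phi\,H(z/N)\,\partial_{0e}\underline g+O(1/N).$$
So (6.10) gives $\mathbf E[\Phi H\langle h,\partial\underline g\rangle]=0$. There are countably many such $g$, and $\mathcal A$ is dense in $L^2(\mathbb P)$. Hence, for almost every $Z$, we have $\langle h,\partial\underline g\rangle=0$ for all bounded local $g$. Corollary 7 now yields
$$\langle h,\xi\rangle=\xi\cdot\sigma(\lambda)\nabla\lambda=\xi\cdot D(\rho)\nabla\rho\qquad\text{for all }\xi\in\mathbb R^d.$$

Finally, let $\Phi$ be a cylinder function. Then $N^{d+1}\partial_{0e}\Phi(\pi)=\partial_e\Phi'(\pi)(z/N)+O(1/N)$. Apply (6.2) and (6.10) to $1_{\{t\le t_0\}}\Phi(\pi)$; the indicator is allowed because of (6.1). With Dynkin's formula and the last display, this gives (5.1) at time $t_0$. ∎

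## 7. Proofs of the theorems

### Theorem 1(i)

*The semigroup.* Let $m(-K)\le\rho_0\le m(K)$. Take $f_0\propto\exp\sum_x\lambda_x\eta_x$, where $\lambda_x$ is the mean of $m^{-1}(\rho_0)$ over the cell of side $1/N$ at $x/N$. Then $f_0$ is $K$-regular. Also $\pi_0^N\to\rho_0\,d\theta$, by the ergodic theorem and $L^1$-approximation of $m^{-1}(\rho_0)$ by continuous functions. Proposition 9 gives existence of $S_t\rho_0$. Lemma 8 gives uniqueness and the contraction property.

*Positivity.* By (4.1) and (4.2), $|\xi|\le C\|\xi+\partial\underline g\|$ for all $g$. So $\sigma(\lambda)$ is positive definite.

*Continuity.* The function $\xi\cdot\sigma(\lambda)\xi$ is an infimum of continuous functions of $\lambda$, so it is upper semicontinuous. For lower semicontinuity, let $\lambda_j\to\lambda$, and let $h^j=\xi+\partial\underline{g_j}$ be within $1/j$ of the infimum at $\lambda_j$. Normalize its potential on $B_n$ to vanish on the range of $\mathsf s_n$.

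These potentials are locally bounded under $\mathbb P\mu^{\lambda_j}$, so we can take weak limits as in Step 2 of Section 6. The limits commute with flips, since the flip densities $e^{(\alpha_x+\lambda_j)(1-2\eta_x)}$ converge. We obtain a closed form $h$ at $\lambda$ with $\|h\|^2\le\liminf_j\xi\cdot\sigma(\lambda_j)\xi$.

By Proposition 5, the variables $\Gamma^L_e(h^j)$ are uniformly integrable and approximate $\Gamma_e^\infty(h^j)$ in $L^1$, uniformly in $j$. So $a(h)=\xi$. Theorem 6 gives $\xi\cdot\sigma(\lambda)\xi\le\|h\|^2$, as required.

*Bounded fields.* Here $w^\lambda$ is comparable to $\chi(\lambda)$ uniformly in $\lambda$, so $D\le C$. For the lower bound, use the selector of case (A) and let $\lambda\le0$. For a closed form $h$ and $b=(x,y)\in\gamma$, the change of variables in Lemma 4 gives
$$\mu^\lambda[1_{A_\gamma}h_b(\bar\eta)^2]\le\frac{p^\lambda_xp^\lambda_y}{p^\lambda_up^\lambda_v}\,\mu^\lambda[h_b^2]\le C\mu^\lambda[h_b^2].$$
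Moreover $\mu^\lambda(A_\gamma)$ decays exponentially in $|\gamma|$, uniformly in $\lambda\le0$. Hence $|a(h)|^2\le C\|h\|^2/\chi(\lambda)$, which gives $D\ge c$. Exchanging particles and holes covers $\lambda\ge0$.

The standard energy inequality now bounds $\iint|\nabla S_t\rho_0|^2$ uniformly over profiles bounded away from 0 and 1. Their $L^1$ limits are therefore weak solutions. Uniqueness is Lemma 8 with $I=[0,1]$. ∎

### Theorem 1(ii)

By Skorokhod's representation theorem, it suffices to treat deterministic initial configurations $\eta^N$ whose empirical measures converge to $\rho_0\,d\theta$.

Fix $K$. Let $\zeta^N$ have density proportional to $\exp\sum_xK(2\eta^N_x-1)\zeta_x$ with respect to $\mu$. This density is $K$-regular, and
$$\limsup_NE\,\mathrm{Av}_x|\zeta_x^N-\eta_x^N|\le\varepsilon_K:=m(-K)+1-m(K).$$
The variables $\zeta^N_x$ are independent. So every subsequence has a further subsequence along which their empirical measure converges in probability to a deterministic profile $\rho_0^K$. This profile satisfies $\|\rho_0^K-\rho_0\|_{L^1}\le\varepsilon_K$.

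Run the two processes under the basic coupling, so that the number of discrepancies never increases. Proposition 9 and the contraction property of $S_t$ give
$$\limsup_NE\sup_{t\le T}\Big|\pi_t^N(H)-\int H\,S_t\rho_0\,d\theta\Big|\le2\|H\|_\infty\,\varepsilon_K .$$
Let $K\to\infty$. ∎

### Theorem 2

Bounded rates and the symmetry of $w$ give $w_{01}\le C(p_0\wedge q_0)\le Ce^{-|\alpha_0|}$. Let $z_j=\mathbb E[e^{|\alpha_0|}\wedge j]$, which tends to infinity, and put $\varphi_j=(e^{|\alpha_0|}\wedge j)/z_j$. Then $\mathbb E\varphi_j=1$ and $\mathbb E[w_{01}\varphi_j^2]\le C/z_j$.

By ergodicity, $\varphi_j-1$ is an $L^2$-limit of functions $\psi\circ\tau_1-\psi$ with $\psi(\alpha)$ bounded and local. So for each $\varepsilon>0$ there is such a $\psi$ with
$$\mathbb E[w_{01}(1+\psi\circ\tau_1-\psi)^2]\le\varepsilon.$$
Taking $g=\psi\,\eta_0$ in (1.2) shows that $D\equiv0$.

Step 1 of Section 6 did not use (A), (B) or (C). For a $K$-regular initial density and smooth $H$, apply (6.3) to
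$$H_x=H(x/N)+N^{-1}H'(x/N)\psi(\tau_x\alpha^N).$$
Cauchy–Schwarz, (6.1) and the ergodic theorem give
$$\limsup_NE\sup_{t\le T}|\pi_t^N(H)-\pi_0^N(H)|\le C\sqrt\varepsilon,$$
with $C$ independent of $\psi$. Let $\varepsilon\to0$ along a sequence. The coupling used for Theorem 1(ii) extends the result to all initial laws. ∎
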